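\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{introA}{Theorem \ref{leaf}}
\newtheorem*{introB}{Corollary \ref{rigid}}
\newtheorem*{introC}{Theorem \ref{stability}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Representations up to homotopy and the linearization of Lie algebroids}
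\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a normal form for a Lie algebroid near a leaf whose homotopy bundle is compact. It shows that the algebroid is linearizable when this bundle has no second real cohomology, as had been conjectured, and it gives the exact condition under which linearization is always possible. The same argument describes all $C^1$-small deformations of the Lie algebroid of a compact groupoid with simply connected source fibers. The proofs rest on the adjoint representation up to homotopy of Arias Abad and Crainic \cite{AC}, and they need no Nash--Moser iteration.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about two related questions. When is a Lie algebroid isomorphic, near a leaf, to its linear approximation? When is it isomorphic to all nearby Lie algebroids? We answer both under a compactness assumption. The assumption concerns only the model: the algebroid that is compared with it is not supposed to be integrable.\\

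{\bf The linearization problem:} Let $L$ be a leaf of a Lie algebroid $A$. The restriction $A_L$ acts on the normal bundle $\nu$ of $L$, and the action algebroid $A_L\ltimes\nu$ is the linear model of $A$ around $L$. Weinstein \cite{We} asked when $A$ is isomorphic to this model near $L$.

If $A_L$ is integrable, it is the Atiyah algebroid of a principal bundle $P\to L$ with simply connected total space, called the homotopy bundle of $L$. The expected answer is that $A$ is linearizable if $P$ is compact and $H^2(P;\R)=0$. This conjecture belongs to the program of Crainic and Fernandes on rigidity in Lie theory and Poisson geometry (see \cite{CF1,CF3}).

Several cases are known. For foliations the statement follows from Reeb stability. When $L$ is a point it is due to Monnier and Zung \cite{MZ}. Its counterparts for Poisson structures are the theorems of Conn \cite{Conn} and of Crainic and M\u{a}rcu\c{t} \cite{CMa}. If $A$ is already known to have a Hausdorff integration, one can use the linearization of proper groupoids \cite{Zu,CS}. The geometric proofs in \cite{CF3,CMa} obtain such an integration from a symplectic realization, which a general algebroid does not have. We know of no earlier proof of the general case.\\

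{\bf Rigidity:} Crainic and Moerdijk \cite{CMo} introduced the deformation cohomology of a Lie algebroid. They conjectured that $H^2_{\mathrm{def}}(A)=0$ when $A$ comes from a proper groupoid with $2$-connected source fibers. Arias Abad and Sch\"atz \cite{AS} deduced this from the vanishing theorem of \cite{AC}. That statement is infinitesimal, and does not say that nearby structures are isomorphic to $A$.

Nonlinear rigidity is known for compact group actions \cite{Pa} and for smooth families of compact groupoids \cite{CMS,dHF}. The result closest to ours is that of M\u{a}rcu\c{t} \cite{Ma} for Poisson structures. It uses the Nash--Moser method, and asks for closeness in a $C^p$-norm where $p$ grows with the dimension.\\

{\bf Representations up to homotopy:} The idea that we take from \cite{AC} is to work with the whole complex $A\to TM$, as a representation up to homotopy, instead of its singular kernel and cokernel. It enters twice.

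First, this complex controls the deformations of a morphism of algebroids. On a source fiber it becomes an elliptic complex. Its cohomology in degrees $0$ and $1$ jumps from fiber to fiber, but in degree $2$ it vanishes if the fiber has no second cohomology. The equation for a morphism from the model to the perturbed algebroid is semilinear. We solve it on each fiber by a contraction, in the manner of Kuranishi \cite{Ku}, and uniqueness makes the solutions descend to the base. Second, when the fibers do have second cohomology, we remove it by a torus extension. We split this extension by averaging with the quasi-action of \cite{AC}.

Other ingredients also have a history. Hodge theory on source fibers is the basis of the tame vanishing lemma of \cite{Ma}. Ellipticity along a compact leaf is used in \cite{CF2}, and Banach space methods for Maurer--Cartan equations on simplices in \cite{SS}. The torus extension is a version of the prequantization in \cite{Cr}.\\

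{\bf Main results:} Let $K$ be the structure group of $P$, and $V$ the normal space at a point of $L$. For $v\in V$, we write $K_v$ for the stabilizer and $\kk_v$ for its Lie algebra.

\begin{introA}
Let $L$ be a leaf of positive codimension with compact homotopy bundle $P$. Every Lie algebroid with the linear model $A_L\ltimes\nu$ is linearizable around $L$ if and only if
\[ \big(H^2(P;\R)\otimes\kk_v\big)^{K_v}=0 \]
for $v$ of principal orbit type. In particular, this holds if $H^2(P;\R)=0$.
\end{introA}

When the condition fails there is still a normal form, in which the linear bracket is changed by one explicit term. It is valid around compact invariant submanifolds as well as leaves (Theorem \ref{normal}). We derive it from a description of all small deformations (Theorem \ref{versal}), which also has the following consequence. Here $\KK(G)$ is the space of smooth invariant families of linear maps from $H_2(s^{-1}(x);\R)$ to the isotropy Lie algebras $\g_x$.

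\begin{introB}
The Lie algebroid $A$ of a compact groupoid $G$ with connected, simply connected source fibers is $C^1$-rigid if and only if $\KK(G)=0$. This is the case if $H^2_{\mathrm{def}}(A)=0$.
\end{introB}

The $C^1$-topology cannot be replaced by the $C^0$-topology (Example \ref{czero}). All these results come from one statement about morphisms, which we quote here in its compact form.

\begin{introC}
Let $A$ be the Lie algebroid of a compact groupoid whose source fibers are connected, simply connected and have no second real cohomology. Then every morphism from $A$ to a Lie algebroid $B$ persists under $C^1$-small perturbations of $B$.
\end{introC}

We do not treat non-compact homotopy bundles, and we do not determine when two of our normal forms are isomorphic.

\section{Preliminaries}

\subsection{Groupoids and algebroids}\label{conventions}

This subsection fixes notation. Everything is of class $C^\infty$, and \cite{MM} is our general reference.

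{\bf Morphisms and distances:} A Lie algebroid $A\to M$ has an anchor $\rho$ and a differential $d$ on $\Omega(A)=\Gamma(\Lambda A^*)$. A bundle map between Lie algebroids is a morphism if the pull-back of forms commutes with the differentials.

Let $B\to N$ be a Lie algebroid and $U\subset N$ a relatively compact open set. We fix finitely many charts and frames covering $\overline U$. If $B'$ is another Lie algebroid structure on the vector bundle $B|_U$, then $\|B'-B\|_U$ denotes the $C^1$-norm over $U$ of the differences between the coefficients of the two anchors and of the two brackets. An algebroid over a closed manifold is \emph{$C^1$-rigid} if it is isomorphic to all structures that are close enough to it in this sense.

{\bf Source fibers:} Let $G$ be a Lie groupoid over $M$ with algebroid $A$, and put $P_x=s^{-1}(x)$. Right translations identify $TP_x$ with $t^*A$, and the resulting map $\theta_x:TP_x\to A$ is a morphism. An arrow $g:x\to y$ gives a diffeomorphism
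\[ r_g:P_y\to P_x,\quad r_g(h)=hg,\qquad\text{with}\quad \theta_x\circ dr_g=\theta_y . \]
A metric on $A$ therefore gives Riemannian metrics on the $P_x$ for which all the $r_g$ are isometries.

\begin{definition}
We call $G$ strongly source-proper if it is Hausdorff, $s$ is proper, and the fibers $P_x$ are connected and simply connected.
\end{definition}

In that case $s$ is a locally trivial fibration. Saturations of closed sets are closed, so a compact invariant set has a basis of invariant neighborhoods. Compact groupoids are understood to be Hausdorff.

\subsection{Isotropy and the quasi-action}\label{isotropy}

The isotropy group $G_x$ has Lie algebra $\g_x=\ker\rho_x$. An arrow $g:x\to y$ induces $\Ad_g:\g_x\to\g_y$. Over each orbit this is a representation, and its derivative is the bracket of $A$. Hence, if the source fibers are connected, a vector subbundle of $A$ contained in $\ker\rho$ is an ideal exactly when it is invariant under $\Ad$.

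The dimension of $\g_x$ varies with $x$. Nevertheless, by \cite[\S 2.4]{AC}, an Ehresmann connection on $G$ gives linear maps
\[ \lambda_g:A_{s(g)}\to A_{t(g)} \]
which depend smoothly on $g$. They form the quasi-action of the adjoint representation up to homotopy. Their defining formula shows that $\lambda_g=\Ad_g$ on $\g_{s(g)}$.

\subsection{The linear model}\label{model}

Let $S\subset M$ be a compact submanifold which is invariant, that is, $\rho(A|_S)\subset TS$. Then $A_S=A|_S$ is a Lie algebroid. It acts on the normal bundle $\nu$ by $\nabla_\alpha\overline X=\overline{[\rho(\alpha),X]}$. The linear model is $A^{\lin}=A_S\ltimes\nu$. We say that $A$ is \emph{linearizable} around $S$ if there is an isomorphism between $A^{\lin}$ and $A$ over neighborhoods of $S$ which induces the identity on $A_S$ and on $\nu$.

Identify a tubular neighborhood of $S$ with $\nu$, and the vector bundle $A$ over it with the pull-back of $A_S$. For $\delta>0$, let $A^\delta$ be the pull-back of the algebroid $A$ by $v\mapsto\delta v$. In bundle coordinates $(x,v)$ and a frame of $A_S$, its anchor and structure functions are
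\[ \sum_i\rho^i_a(x,\delta v)\,\partial_{x^i}+\sum_j\delta^{-1}\rho^j_a(x,\delta v)\,\partial_{v^j},
\qquad c_{ab}^e(x,\delta v). \]
The normal coefficients $\rho^j_a$ vanish on $S$. So the family extends smoothly to $\delta=0$, and $A^0=A^{\lin}$. Every $A^\delta$ restricts to $A_S$ over $S$.

\section{Stability of morphisms}

\subsection{The curvature of a bundle map}

Our aim in this subsection is to write the equation for a morphism in a form where derivatives occur only linearly. The language of curvatures follows \cite{BKS}.

Let $\varphi:A\to B$ be a morphism covering $f:M\to N$. Put
\[ E^0=f^*B,\qquad E^1=f^*TN,\qquad
\EE^k=(\Lambda^kA^*\otimes E^0)\oplus(\Lambda^{k-1}A^*\otimes E^1). \]
Choose a Riemannian metric on $N$ and a connection on $B$. For small $v\in E^1_x$, let $T_v:B_{f(x)}\to B_{\exp v}$ be parallel transport along the geodesic. A small section $u=(a,v)$ of $\EE^1$ defines a bundle map
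\[ \varphi_u=T_v\circ(\varphi+a):A\to B. \]

The map $v\mapsto(x,\exp v)$ identifies a neighborhood $W$ of the zero section of $E^1$ with a neighborhood of the graph of $f$ in $M\times N$. Over $W$, we identify the pull-back of $A\oplus E^0$ with the product algebroid $A\times B$ by $(\alpha,b)\mapsto(\alpha,T_v(\varphi(\alpha)+b))$. Let $\mathcal C$ be the algebra of forms of $A\times B$ over $W$, and $Q$ its differential. It contains $(\Omega(A),d)$ as a differential subalgebra.

Local frames of $E^1$ and $E^0$ give fiber coordinates $z^I\in\mathcal C$, of degrees $0$ and $1$ respectively. We write $\partial_I$ for the left derivative with respect to $z^I$, and $q^I=Qz^I$. Pull-back along the graph of $\varphi_u$ is an algebra map $u^*:\mathcal C\to\Omega(A)$. It is the identity on $\Omega(A)$, and it sends $z^I$ to the component $u^I$ of $u$.

\begin{definition}
The curvature $R(u)\in\Gamma(\EE^2)$ and the operators $D_u:\Gamma(\EE^k)\to\Gamma(\EE^{k+1})$ are given by
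\begin{equation}\label{formulas}
R(u)^I=du^I-u^*q^I,\qquad
(D_u\eta)^I=d\eta^I+(-1)^k\sum_J\eta^J\,u^*(\partial_Jq^I).
\end{equation}
We write $D=D_0$.
\end{definition}

These are independent of the frames: if $z$ is replaced by $mz$, where $m$ is a matrix of functions on $M$, the terms containing $dm$ cancel.

\begin{lemma}\label{curvature}
\begin{enumerate}
\item $\varphi_u$ is a morphism if and only if $R(u)=0$.
\item $D_uR(u)=0$ for every $u$.
\item $D^2=0$, and $D$ is the linearization of $R$ at $u=0$.
\end{enumerate}
The first two statements do not require $\varphi$ to be a morphism.
\end{lemma}

\begin{proof}
The map $\widehat R=du^*-u^*Q$ is a derivation along $u^*$ which vanishes on $\Omega(A)$. By the chain rule,
\[ \widehat R=\sum_JR(u)^J\,u^*\partial_J . \]
The graph of $\varphi_u$ is a morphism exactly when $\widehat R=0$, which proves (1). From $d^2=0$ and $Q^2=0$ we get $d\widehat R+\widehat RQ=0$. Applying this to $z^I$ gives (2).

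For $\eta\in\Gamma(\EE^k)$, put $\widehat\eta=\sum_J\eta^J\,0^*\partial_J$. This identifies $\Gamma(\EE^k)$ with the derivations of degree $k-1$ along $0^*$ which vanish on $\Omega(A)$. Since $\varphi$ is a morphism, $0^*$ is a chain map, and so $d\widehat\eta+(-1)^k\widehat\eta Q$ is again such a derivation. Evaluating on the $z^I$ shows that it is $\widehat{D\eta}$. It follows that $D^2=0$. The last claim is the Taylor expansion of $u^*q^I$, whose constant term $0^*q^I$ is zero.
\end{proof}

The operator $D$ satisfies the Leibniz rule over $\Omega(A)$. It is thus a representation up to homotopy of $A$ on $E^0\oplus E^1$, in the sense of \cite{AC1}. Its component $E^0\to E^1$ is the anchor of $B$. This is the pull-back by $\varphi$ of the adjoint representation of $B$.

Now let $C\subset M$ be compact, and let $U$ be a relatively compact open neighborhood of $f(C)$. Let $B'$ be a second algebroid structure over $U$, with $\varepsilon=\|B'-B\|_U\leq1$. We keep all the identifications, and use primes for the objects defined by $B'$. They are defined near $C$ for $|u|\leq r_0$, where $r_0>0$ does not depend on $B'$.

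\begin{lemma}\label{estimates}
We have
\[ R'(u)=Du+F(u),\qquad D'_u=D+Z(u), \]
where the values of $F(u)$ and of the bundle map $Z(u)$ at $x$ are smooth functions of $x$ and $u(x)$ alone. Over $C$, in fixed local trivializations,
\[ |F|+|\partial_xF|\leq C_0(\varepsilon+|u|^2),\qquad
|\partial_uF|+|Z|\leq C_0(\varepsilon+|u|), \]
with $C_0$ independent of $B'$.
\end{lemma}

\begin{proof}
The first assertion is read off from (\ref{formulas}). If $B'=B$, then $F$ vanishes to second order along $u=0$ by Lemma \ref{curvature}, and $Z(0)=0$. Passing to $B'$ changes $q^I$ by $(Q'-Q)z^I$. The coefficients of this element are combinations, with fixed smooth coefficients, of the differences between the structure functions of $B'$ and $B$. No derivative of those differences occurs. So they have $C^1$-norm $O(\varepsilon)$, and the estimates follow.
\end{proof}

\subsection{The vanishing theorem}

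The next lemma uses the infinitesimal form of the spectral sequence of a regular representation up to homotopy \cite[\S 3.4]{AC}.

\begin{lemma}\label{vanishing}
Let $P$ be connected and simply connected, and let $D$ be a representation up to homotopy of $TP$ on $E^0\oplus E^1$. If $H^2(P;\R)=0$, then $D$ has no cohomology in degree $2$.
\end{lemma}

\begin{proof}
Write $D=\partial+\nabla+\Theta$. Here $\partial:E^0\to E^1$ is a bundle map, $\nabla$ is a connection, and $\Theta$ is a $2$-form with values in $\Hom(E^1,E^0)$. The equation $D^2=0$ implies that $\partial$ is parallel, so it has constant rank. It also implies that $\nabla$ is flat on $\mathcal H^0=\ker\partial$ and on $\mathcal H^1=\operatorname{coker}\partial$. These flat bundles are trivial. Filtering by form degree gives a spectral sequence with
\begin{equation}\label{spectral}
\mathcal E_2^{i,j}=H^i(P;\R)\otimes\mathcal H^j .
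\end{equation}
Its terms of total degree $2$ are $H^2(P;\R)\otimes\mathcal H^0$ and $H^1(P;\R)\otimes\mathcal H^1$, and both vanish.
\end{proof}

For the rest of this section, $A$ is the algebroid of a strongly source-proper groupoid $G$, and $H^2(P_x;\R)=0$ for all $x$. Pulling back $D$ along $\theta_x$ gives a differential $D_x$ on the sections of $t^*\EE^\bullet$ over $P_x$. Choose metrics on $A$, $E^0$ and $E^1$. They define the formal adjoint $D_x^*$ and the operator
\[ \Delta_x=D_xD_x^*+D_x^*D_x\qquad\text{on }\ \Gamma(P_x;t^*\EE^2). \]
The maps $r_g$ intertwine all these operators.

To compare nearby fibers, we use local trivializations $s^{-1}(O_0)\cong O_0\times P$ in which the units correspond to $O_0\times\{p_0\}$. We also identify each $t^*\EE^k$ there with the pull-back of a bundle on $P$.

\begin{proposition}\label{green}
The operator $\Delta_x$ is invertible, and $h_x=D_x^*\Delta_x^{-1}$ extends to a bounded operator
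\[ h_x:C^0(P_x;t^*\EE^2)\to C^0(P_x;t^*\EE^1). \]
In the trivializations above, $h_x$ is a smooth function of $x$ for the operator norm. The lowest eigenvalue of $\Delta_x$ has a positive lower bound on each compact subset of $M$.
\end{proposition}

\begin{proof}
Up to terms of order zero, $D_x$ is a covariant exterior derivative. Hence $\Delta_x$ is elliptic, and it is formally self-adjoint. If $\Delta_x\eta=0$, then $D_x\eta=0$ and $D_x^*\eta=0$. Lemma \ref{vanishing} gives $\eta=D_x\zeta$, so $\|\eta\|^2=\langle\zeta,D_x^*\eta\rangle=0$.

Since $P_x$ is compact, elliptic theory shows that $\Delta_x:W^{2,m}\to L^m$ is an isomorphism for $1<m<\infty$. Its coefficients are smooth on $O_0\times P$. So $\Delta_x$ and its inverse are smooth in $x$ for the operator norms. The case $m=2$ gives the bound on the eigenvalue. For $m>\dim P$, the operator $h_x$ is the composite
\[ C^0\subset L^m\xrightarrow{\ \Delta_x^{-1}\ }W^{2,m}\xrightarrow{\ D_x^*\ }W^{1,m}\subset C^0, \]
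which proves the other claims.
\end{proof}

\subsection{The stability theorem}

\begin{theorem}\label{stability}
Let $A$ be the algebroid of a strongly source-proper groupoid with $H^2(P_x;\R)=0$ for all $x$, and let $\varphi:A\to B$ be a morphism covering $f$. Let $O\subset M$ be an invariant, relatively compact open set, and $U$ a relatively compact open neighborhood of $f(\overline O)$.

There are constants $\varepsilon_0,C>0$ with the following property. For every Lie algebroid structure $B'$ on $B|_U$ with $\varepsilon=\|B'-B\|_U<\varepsilon_0$, there is a smooth morphism
\[ \varphi'=\varphi_u:A|_O\to B',\qquad \|u\|_{C^1(O)}\leq C\varepsilon . \]
If $L\subset O$ is an orbit and $\varphi|_{A_L}$ is already a morphism to $B'$, then $\varphi'=\varphi$ over $L$.
\end{theorem}

\begin{proof}
The set $\overline O$ is compact and invariant. We use Lemma \ref{estimates} over it, and cover it by finitely many trivializations. All constants below are uniform in $x\in O$ and independent of $B'$.

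We first solve, on each fiber, the equation
\begin{equation}\label{fixed}
w=-h_xF(w),\qquad w\in C^0(P_x;t^*\EE^1),
\end{equation}
where $F$ is applied pointwise. Let $C_1$ bound the norms of the $h_x$. Fix $r<r_0$ with $4C_0C_1r\leq1$, and suppose that $\varepsilon\leq r$ and $2C_0C_1\varepsilon<r$. On the closed ball of radius $r$, the right hand side of (\ref{fixed}) has Lipschitz constant at most $1/2$. Its value at $0$ has norm at most $C_0C_1\varepsilon$. So (\ref{fixed}) has a unique solution $w_x$ in this ball, and
\[ \|w_x\|_{C^0}\leq2C_0C_1\varepsilon<r. \]

Next we descend to the base. For $g:x\to y$, the section $w_x\circ r_g$ solves (\ref{fixed}) on $P_y$. By uniqueness it equals $w_y$. Putting $u(y)=w_y(1_y)$, we obtain
\begin{equation}\label{descent}
w_x(g)=u(t(g))\qquad\text{for all } g\in P_x .
\end{equation}

We now show that $u$ is smooth. In a trivialization, $(x,w)\mapsto F(w)$ is a smooth map with values in $C^0(P)$, since it is given by composition with a smooth function. By Proposition \ref{green}, the map $(x,w)\mapsto w+h_xF(w)$ is smooth too. Its derivative in $w$ has an inverse of norm at most $2$. The implicit function theorem shows that $x\mapsto w_x$ is a smooth map into $C^0(P)$, and that
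\[ \|\partial_xw_x\|\leq2\big(\|\partial_xh_x\|\,\|F(w_x)\|+\|h_x\|\,\|(\partial_xF)(w_x)\|\big)\leq C_2\varepsilon . \]
Evaluation at $p_0$ is a bounded linear map. Therefore $u(x)=w_x(p_0)$ is smooth, and $\|u\|_{C^1(O)}\leq C\varepsilon$. By (\ref{descent}), each $w_x$ is smooth on $P_x$.

It remains to prove that $R'(u)=0$. Let $R_x$ be the pull-back of $R'(u)$ to $P_x$, and put $\eta=\Delta_x^{-1}F(w_x)$. Then $w_x=-D_x^*\eta$, so
\[ R_x=D_xw_x+F(w_x)=-D_xD_x^*\eta+\Delta_x\eta=D_x^*D_x\eta . \]
In particular $D_x^*R_x=0$. Lemma \ref{curvature}(2), applied to $B'$, gives $D_xR_x=-Z(w_x)R_x$. Let $\mu>0$ be a lower bound for the eigenvalues of the $\Delta_x$. In the $L^2$-norm,
\[ \mu\|R_x\|^2\leq\langle\Delta_xR_x,R_x\rangle=\|D_xR_x\|^2\leq C_3\varepsilon^2\|R_x\|^2 . \]
For $C_3\varepsilon^2<\mu$ this forces $R_x=0$. Hence $\varphi_u$ is a morphism to $B'$.

Finally, if $\varphi|_{A_L}$ is a morphism to $B'$, then $F(0)=R'(0)$ vanishes along $L$. For $x\in L$ the solution of (\ref{fixed}) is then $w_x=0$.
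\end{proof}

\section{The second homology of the source fibers}

Throughout this section $G$ is strongly source-proper, with no condition on $H^2(P_x;\R)$. The spaces
\[ \ft_x=H_2(P_x;\R) \]
form a vector bundle $\ft$ over $M$. It contains the bundle of lattices $\Lambda$ given by the integral classes. An arrow $g$ acts on $\ft$ by $(r_{g^{-1}})_*$, and this representation preserves $\Lambda$.

\subsection{The torus extension}

\begin{proposition}\label{extension}
There is an extension of Lie groupoids over $M$,
\[ 1\to\ft/\Lambda\to\widetilde G\to G\to1, \]
which induces the given action on $\ft$, and for which the real Chern class of the torus bundle $\widetilde P_x\to P_x$ is, up to sign, the identity of $H_2(P_x;\R)$. The groupoid $\widetilde G$ is strongly source-proper, and $H^2(\widetilde P_x;\R)=0$.
\end{proposition}

\begin{proof}
We follow the path construction of \cite{Cr}. Choose a metric on $A$. Let $\omega_x$ be the harmonic $\ft_x$-valued $2$-form on $P_x$ whose integral over any cycle is the class of that cycle. The spaces of harmonic forms have locally constant dimension, so $\omega_x$ is smooth in $x$. By uniqueness, $r_g^*\omega_x=g^{-1}\cdot\omega_y$ for $g:x\to y$.

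Consider the pairs $(\gamma,\tau)$, where $\gamma$ is a piecewise smooth path in $P_x$ starting at $1_x$, and $\tau\in\ft_x/\Lambda_x$. Identify $(\gamma_0,\tau_0)$ with $(\gamma_1,\tau_1)$ if the paths have the same endpoint and
\[ \tau_1-\tau_0=\int_\Sigma\omega_x,\qquad\text{where }\ \partial\Sigma=\gamma_0-\gamma_1 . \]
Such a chain $\Sigma$ exists because $P_x$ is simply connected, and the integral is well defined modulo $\Lambda_x$. Let $\widetilde G$ be the set of classes. If $\gamma$ ends at $g:x\to y$ and $\gamma'$ lies in $P_y$, set
\[ (\gamma',\tau')\cdot(\gamma,\tau)=\big(\gamma\text{ followed by }r_g\circ\gamma',\ \tau+g^{-1}\cdot\tau'\big). \]
The invariance of $\omega$ makes this well defined. We obtain an extension of $G$ by $\ft/\Lambda$ with the required action.

Over a small open subset of $G$, we can choose paths depending smoothly on their endpoints, and use $\tau$ as a fiber coordinate. Two such choices are locally joined by a smooth family of homotopies. So the changes of coordinates and the structure maps are smooth. Thus $\widetilde G\to G$ is a locally trivial bundle with compact fibers, and $\widetilde G$ is Hausdorff with proper source map.

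The bundle $\widetilde P_x\to P_x$ is the usual principal torus bundle with curvature $\pm\omega_x$. Hence the boundary map $\pi_2(P_x)=H_2(P_x;\Z)\to\Lambda_x$ is, up to sign, the natural surjection. The homotopy sequence shows that $\pi_1(\widetilde P_x)=0$ and that $\pi_2(\widetilde P_x)$ is finite. By the Hurewicz theorem, $H^2(\widetilde P_x;\R)=0$.
\end{proof}

We denote the corresponding extension of algebroids by
\[ 0\to\ft\to\widetilde A\xrightarrow{\ \pr\ }A\to0 . \]
The next lemma uses averaging as in the vanishing theorem of \cite{AC}. The quasi-action makes the formula smooth, and it is a true action on the part that matters.

\begin{lemma}\label{splitting}
There is a smooth bundle projection $p:\widetilde A\to\ft$ whose restriction to the isotropy Lie algebras is $\widetilde G$-equivariant.
\end{lemma}

\begin{proof}
Take any projection $p_0$, and a quasi-action $\lambda$ of $\widetilde G$ on $\widetilde A$ as in Subsection \ref{isotropy}. Let $dg$ be the normalized Riemannian measure on $\widetilde P_x$ given by a metric on $\widetilde A$. These measures are invariant under right translations. Define
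\[ p(a)=\int_{\widetilde P_x}g^{-1}\cdot p_0(\lambda_ga)\,dg,\qquad a\in\widetilde A_x . \]
This is smooth, and it is the identity on $\ft$. If $\rho(a)=0$, then $\lambda_ga=\Ad_ga$. For an arrow $k:x\to y$ we get
\[ p(\Ad_ka)=\int_{\widetilde P_y}k\cdot(gk)^{-1}\cdot p_0(\Ad_{gk}a)\,dg=k\cdot p(a). \qedhere\]
\end{proof}

\subsection{Twisted brackets}

Fix any $\widetilde G$ and $p$ with the properties in Proposition \ref{extension} and Lemma \ref{splitting}. We identify $\widetilde A$ with $A\oplus\ft$ by $(\pr,p)$. The isotropy algebras become $\g_x\oplus\ft_x$, and $\widetilde G$ acts on the two summands separately, through $G$. There is a form $c\in\Gamma(\Lambda^2A^*\otimes\ft)$ such that
\[ [(\alpha,0),(\beta,0)]=([\alpha,\beta],c(\alpha,\beta)). \]

\begin{definition}
Let $\KK(G)$ be the space of smooth bundle maps $\kappa:\ft\to A$ such that $\rho\circ\kappa=0$ and $\kappa(g\cdot\tau)=\Ad_g\kappa(\tau)$. For $\kappa\in\KK(G)$, let $A_\kappa$ be the vector bundle $A$ with the anchor $\rho$ and the bracket
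\[ [\alpha,\beta]_\kappa=[\alpha,\beta]+\kappa(c(\alpha,\beta)). \]
\end{definition}

For an arbitrary bundle map $\kappa:\ft\to A$, put
\[ \pr_\kappa(\alpha,\tau)=\alpha+\kappa(\tau),\qquad
I_\kappa=\ker\pr_\kappa=\{(-\kappa(\tau),\tau)\}. \]

\begin{lemma}\label{ideal}
The subbundle $I_\kappa$ is an ideal of $\widetilde A$ contained in the kernel of the anchor if and only if $\kappa\in\KK(G)$. In that case $A_\kappa$ is a Lie algebroid, and $\pr_\kappa$ identifies it with $\widetilde A/I_\kappa$.
\end{lemma}

\begin{proof}
The anchor vanishes on $I_\kappa$ exactly when $\rho\circ\kappa=0$. By Subsection \ref{isotropy}, $I_\kappa$ is then an ideal exactly when it is invariant under $\widetilde G$. Since $\widetilde G$ acts on the two summands separately, this means that $\kappa$ is equivariant. The formula for the bracket follows by applying $\pr_\kappa$ to $[(\alpha,0),(\beta,0)]$.
\end{proof}

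These algebroids are seldom integrable.

\begin{lemma}\label{torus}
Let $\kappa\in\KK(G)$ and $x\in M$.
\begin{enumerate}
\item If the restriction of $A_\kappa$ to the orbit of $x$ is integrable, then $(I_\kappa)_x$ is the Lie algebra of a torus in $\widetilde G_x$.
\item Fix $G_x$-invariant inner products on $\ft_x$ and $\g_x$. The linear maps $\ft_x\to\g_x$ whose graphs are Lie algebras of tori in $\widetilde G_x$ have only countably many different norms.
\end{enumerate}
\end{lemma}

\begin{proof}
The source fibers of $\widetilde G$ are simply connected. By Lie's second theorem, $\pr_\kappa$ integrates over the orbit to a morphism of groupoids. Its kernel in the compact group $\widetilde G_x$ is closed, and has Lie algebra $(I_\kappa)_x$. This algebra is abelian, because the homomorphism $p:\g_x\oplus\ft_x\to\ft_x$ is injective on it. This proves (1).

Every torus in $\widetilde G_x$ is conjugate to a subtorus of a fixed maximal torus, so there are countably many conjugacy classes. Conjugate graphs belong to maps of equal norm. This proves (2).
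\end{proof}

\section{Rigidity and linearization}

\subsection{The statements}

The first theorem says that the twisted brackets exhaust the small deformations. In particular, such deformations never change the singular foliation, up to diffeomorphism.

\begin{theorem}\label{versal}
Let $A$ be the algebroid of a strongly source-proper groupoid $G$. Let $O$ be an invariant, relatively compact open set, and $U$ a relatively compact open neighborhood of $\overline O$. Let $A'$ be a Lie algebroid structure on $A|_U$. If $\varepsilon=\|A'-A\|_U$ is small enough, there are $\kappa\in\KK(G|_O)$ and an isomorphism
\[ \Phi:(A|_O)_\kappa\to A'|_{O'} \]
onto the restriction of $A'$ to an open subset $O'\subset U$. Both the $C^1$-norm of $\kappa$ and the $C^1$-distance from $\Phi$ to the inclusion are $O(\varepsilon)$. Over any orbit on which $A'$ restricts to the same algebroid as $A$, we have $\Phi=\id$ and $\kappa=0$.
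\end{theorem}

\begin{corollary}\label{rigid}
Let $G$ be a compact Lie groupoid with connected, simply connected source fibers, and $A$ its algebroid. If $\KK(G)=0$, then $A$ is $C^1$-rigid. Otherwise $A$ is a $C^\infty$-limit of non-integrable algebroids. Moreover, $H^2_{\mathrm{def}}(A)=0$ implies $\KK(G)=0$.
\end{corollary}

We turn to linearization. Let $S$ be a compact invariant submanifold of an arbitrary Lie algebroid $A$. Suppose that $A_S$ is integrated by a compact groupoid $H$ with connected, simply connected source fibers. Then $H$ acts on $\nu$, and $G=H\ltimes\nu$ is a strongly source-proper integration of $A^{\lin}$. We take $\widetilde G=\widetilde H\ltimes\nu$, with $p$ and $c$ pulled back from $S$.

\begin{theorem}\label{normal}
In this situation, there are an invariant neighborhood $O$ of $S$ in $\nu$ and an element $\kappa\in\KK(G|_O)$, vanishing on $S$, such that $A$ is isomorphic near $S$ to $(A^{\lin}|_O)_\kappa$. The isomorphism induces the identity on $A_S$ and on $\nu$.
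\end{theorem}

Suppose now that $S=L$ is a leaf with compact homotopy bundle $P$ and structure group $K$. Then $\nu=P\times_KV$. Restriction to $V$ identifies $\kappa$ with a smooth $K$-equivariant map, defined near the origin,
\begin{equation}\label{kappa}
\kappa:V\to H^2(P;\R)\otimes\kk,\qquad\text{with }\ \kappa(v)\in H^2(P;\R)\otimes\kk_v .
\end{equation}

\begin{theorem}\label{leaf}
Let $L$ be a leaf of $A$ of positive codimension, with compact homotopy bundle $P$.
\begin{enumerate}
\item Every Lie algebroid with the linear model $A_L\ltimes\nu$ is linearizable around $L$ if and only if $(H^2(P;\R)\otimes\kk_v)^{K_v}=0$ for $v\in V$ of principal orbit type. In particular, $A$ is linearizable if $H^2(P;\R)=0$.
\item In general, $A$ is linearizable around $L$ if and only if its restriction to each leaf contained in some neighborhood of $L$ is integrable.
\end{enumerate}
\end{theorem}

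The identity component of $K$ acts trivially on $H^2(P;\R)$. So the condition in (1) also holds, whatever $H^2(P;\R)$ is, when the principal $\kk_v$ is zero or semisimple.

The last statement is a variant of the theorem of M\u{a}rcu\c{t} \cite{Ma}. He does not assume simple connectivity, and he controls the embedding in $C^1$. In exchange, we need only two derivatives in every dimension.

\begin{corollary}\label{poisson}
Let $(M,\pi)$ be a Poisson manifold whose cotangent algebroid is integrated by a strongly source-proper groupoid with $H^2(P_x;\R)=0$ for all $x$. Let $O$ and $U$ be as in Theorem \ref{versal}. For every Poisson structure $\pi'$ on $U$ which is close enough to $\pi$ in $C^2$, there is a Poisson open embedding $(O,\pi)\to(U,\pi')$.
\end{corollary}

\begin{example}\label{czero}
Corollary \ref{rigid} fails for the $C^0$-topology. By Brieskorn \cite{Br}, the link of $z_0^7+z_1^2+\dots+z_5^2=0$ is diffeomorphic to $S^9$. The group $SO(3)$ acts on it through $z_1,z_2,z_3$, and the fixed set is a lens space with fundamental group $\Z/7$. By the slice theorem and the disc theorem, we can identify the link with $\R^9\cup\{\infty\}$ so that the action is linear outside the unit ball.

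Conjugating by homotheties, we get actions whose generators converge uniformly to those of the linear action. The fixed set of the linear action is $S^3$. The fixed set is the zero set of the anchor, so these action algebroids are not isomorphic to their limit. However, the limit is the algebroid of $G=SU(2)\ltimes S^9$, and $\KK(G)=0$.
\end{example}

\subsection{The proofs}

\begin{proof}[Proof of Theorem \ref{versal}]
Choose an invariant open set $O_1$ with $\overline O\subset O_1$ and $\overline{O_1}\subset U$. By Proposition \ref{extension}, Theorem \ref{stability} applies to $\widetilde G$ and the morphism $\pr:\widetilde A\to A$. It gives a morphism
\[ \pr':\widetilde A|_{O_1}\to A' \]
at $C^1$-distance $O(\varepsilon)$ from $\pr$. For small $\varepsilon$, its base map restricts to a diffeomorphism from $O$ onto an open set $O'$. Likewise, its restriction $\Phi$ to the summand $A|_O$ is an isomorphism of vector bundles onto $A'|_{O'}$.

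Put $\kappa=\Phi^{-1}\circ\pr'|_{\ft}$, so that $\pr'=\Phi\circ\pr_\kappa$ over $O$. The kernel of a morphism covering a diffeomorphism is an ideal on which the anchor vanishes. Here this kernel is $I_\kappa$. By Lemma \ref{ideal}, $\kappa\in\KK(G|_O)$ and $\Phi$ is an isomorphism of algebroids from $(A|_O)_\kappa$ to $A'|_{O'}$. The estimates and the last assertion follow from the corresponding parts of Theorem \ref{stability}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
If $\KK(G)=0$, apply Theorem \ref{versal} with $O=U=M$. If $\kappa\in\KK(G)$ and $\kappa_x\neq0$, Lemma \ref{torus} shows that $A_{\delta\kappa}$ is non-integrable for all but countably many $\delta\in\R$. These algebroids converge to $A$ as $\delta\to0$.

Suppose that $H^2_{\mathrm{def}}(A)=0$, and let $\kappa\in\KK(G)$. For $\varphi=\id$, the proof of Lemma \ref{curvature} identifies $(\Gamma(\EE^\bullet),D)$ with the derivations of $\Omega(A)$. This is the deformation complex of \cite{CMo}. Up to sign, $(\kappa\circ c,0)$ is the cocycle of the family $A_{\delta\kappa}$. It is exact, and so is its pull-back to $P_x$.

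Up to sign, the form $c$ pulls back to the curvature of the connection on $\widetilde P_x\to P_x$ defined by $p$. So in the spectral sequence (\ref{spectral}), our cocycle represents
\[ \pm\kappa_x\in H^2(P_x;\R)\otimes\g_x=\mathcal E_2^{2,0}. \]
The only differential into this term starts at $\mathcal E_2^{0,1}=T_xM/\rho(A_x)$, and it is zero. Indeed, differentiate the morphisms $\theta_y:TP_y\to A$ with respect to $y$, in a trivialization of $s$. This produces $D_x$-cocycles of degree one whose $T_xM$-component at $1_x$ is arbitrary. Hence $\kappa_x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Let $O$ be an invariant, relatively compact neighborhood of $S$ in $\nu$. The algebroids $A^\delta$ of Subsection \ref{model} converge to $A^{\lin}$ on compact sets, and they agree with it over $S$. For small $\delta>0$, Theorem \ref{versal} gives an element $\kappa$ which vanishes on $S$, and an open embedding of $(A^{\lin}|_O)_\kappa$ in $A^\delta$ which is the identity on $A_S$. Composing with the dilation by $\delta$, we get an open embedding $\Psi$ in $A$.

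The map $\Psi$ induces an automorphism $\ell$ of $\nu$. The normal representation depends only on the anchor, which twisting does not change. So $\ell$ commutes with $A_S$, and therefore with $H$. It thus defines automorphisms of $G$ and of $\widetilde G$ which preserve $c$. Replacing $O$, $\kappa$ and $\Psi$ by $\ell(O)$, $\kappa\circ\ell^{-1}$ and $\Psi\circ\ell^{-1}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{leaf}]
By Theorem \ref{normal}, any algebroid with the given linear model is isomorphic near $L$ to a twist of $A^{\lin}$. The twisting map $\kappa$ is as in (\ref{kappa}), it is defined on an invariant ball in $V$, and $\kappa(0)=0$.

(1) By equivariance, $\kappa(v)$ lies in $(H^2(P;\R)\otimes\kk_v)^{K_v}$. If this space is zero for principal $v$, then $\kappa$ vanishes on a dense set. Hence $\kappa=0$.

Conversely, suppose that it contains an element $\xi\neq0$, for a principal $v\neq0$. The points $v_n=v/n$ have the same stabilizer as $v$. Their orbits have disjoint invariant neighborhoods of the form $K/K_v\times D_n$, where $K$ acts trivially on the disc $D_n$. We take these neighborhoods to shrink to the origin. Choose compactly supported functions $\chi_n$ on $D_n$, equal to $1$ at $v_n$. Define
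\[ \kappa(kK_v,y)=\delta_n\,\chi_n(y)\,k\cdot\xi\qquad\text{on }K/K_v\times D_n, \]
and $\kappa=0$ elsewhere. If the $\delta_n>0$ decrease fast enough, $\kappa$ is smooth and flat at $0$. Then $A^{\lin}_\kappa$ has linear model $A^{\lin}$.

By Lemma \ref{torus}, we can choose each $\delta_n$ outside a countable set so that $A^{\lin}_\kappa$ is not integrable over the leaf through $v_n$. Every neighborhood of $L$ contains such a leaf. As $A^{\lin}$ is integrable, $A^{\lin}_\kappa$ is not linearizable.

(2) The condition is necessary because $A^{\lin}$ is integrable. Conversely, suppose that it holds. The leaves of the normal form are compact, so they are whole leaves of $A$. After shrinking the ball, we may assume that the algebroid is integrable over each of them.

Let $\widetilde K$ be the isotropy group of $\widetilde H$. By Lemma \ref{torus}(1), the graph of $-\kappa(v)$ is the Lie algebra of a torus in $\widetilde K_v\subset\widetilde K$. By Lemma \ref{torus}(2), applied to $H$, the continuous function $|\kappa(v)|$ takes only countably many values on the ball. So it is constant. Since $\kappa(0)=0$, we get $\kappa=0$.
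\end{proof}

\begin{proof}[Proof of Corollary \ref{poisson}]
Let $A$ be the cotangent algebroid of $\pi$, and let $\varepsilon$ be the $C^2$-distance from $\pi'$ to $\pi$. The two cotangent algebroids are at $C^1$-distance $O(\varepsilon)$, and $\ft=0$. Theorem \ref{versal} gives an isomorphism between them over a fixed invariant open set $O_1\supset\overline O$, covering an embedding $f$. Compose it with the transpose of $df$. We obtain an isomorphism $\sigma$ from $A|_{O_1}$ to the cotangent algebroid of $f^*\pi'$. It covers the identity, and $\|\sigma-\id\|_{C^0}=O(\varepsilon)$.

Consider the following equations on a bundle map $\sigma:A\to T^*M$, taken from \cite{BCWZ}:
\[ \langle\sigma\alpha,\rho\beta\rangle=-\langle\sigma\beta,\rho\alpha\rangle,\qquad
\sigma[\alpha,\beta]=L_{\rho\alpha}\sigma\beta-i_{\rho\beta}\,d\sigma\alpha . \]
For invertible $\sigma$, they say that $\rho\circ\sigma^{-1}$ is a bivector and that $\sigma$ carries the bracket of $A$ to its Koszul bracket. The bivector is then Poisson. The equations are linear in $\sigma$, so they hold for the invertible maps $\sigma_r=(1-r)\,\id+r\sigma$, $0\leq r\leq1$. We obtain a path of Poisson structures $\pi_r$ from $\pi$ to $f^*\pi'$, and $\sigma_r$ identifies their cotangent algebroids with $A$.

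The form $\sigma_r^*\dot\pi_r\in\Omega^2(A|_{O_1})$ is closed, with $C^0$-norm $O(\varepsilon)$. Apply the ordinary Hodge operator $d^*\Delta^{-1}$ to it on each $P_x$. As in the proof of Theorem \ref{stability}, the results descend to a smooth primitive $\xi_r\in\Omega^1(A|_{O_1})$. It is smooth in $r$ and has $C^0$-norm $O(\varepsilon)$. The vector fields $X_r=(\sigma_r^*)^{-1}\xi_r$ satisfy $\dot\pi_r+L_{X_r}\pi_r=0$. They are uniformly small, so their flow $\psi_r$ exists on $O$ up to time one and stays in $O_1$. The required embedding is $f\circ\psi_1$.
\end{proof}

\end{document}
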